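\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[teo]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\eps}{\varepsilon}
\newcommand{\claim}[1]{\medskip\noindent{\bf Claim #1.}}

\title{Gradient steady Ricci solitons collapsing along tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the possible geometries at infinity of gradient steady Ricci solitons with nonnegative curvature operator which collapse along the orbits of a standard torus action of any rank. The asymptotic cone is a convex Euclidean cone, and its facets are tied to the limiting flat torus by an equation and an inequality. Conversely, every cone and every torus obeying these conditions occur. The main tool is a sharp heat inequality for the least area of an invariant disc.
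\end{abstract}

\maketitle

\section{The results}

A complete Riemannian manifold $(M^n,g)$ together with a smooth function $f$ is a {\it gradient steady Ricci soliton} if
\begin{equation}\label{steady}
R_{ij}+\nabla_i\nabla_jf=0 .
\end{equation}
Under the Ricci flow such a metric changes only by diffeomorphisms. The classical examples are Hamilton's cigar and the Bryant soliton, and a central problem is to describe all the others that have nonnegative curvature.

Cao, Catino, Chen, Mantegazza and Mazzieri \cite{CCCMM} characterized the Bryant soliton through the Bach tensor, and pointed out that uniqueness should not be expected in general when $n\ge4$. Brendle \cite{Br} proved Perelman's conjecture that it is the only nonflat noncollapsed example in dimension three. The noncollapsed solitons with positive curvature operator in dimension four have recently been classified by Fang \cite{Fa} and Deng \cite{De}.

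In the collapsed case, Lai \cite{L1,L2,L3} showed that a positively curved three-dimensional soliton other than Bryant's is a {\it flying wing}, which collapses along a circle to a planar sector, and that every sector angle in $(0,\pi)$ occurs. For $n\ge4$ there are the K\"ahler examples of Apostolov--Cifarelli \cite{AC} and Chan--Conlon--Lai \cite{CCL}, and the families of Lavoyer--Peachey \cite{LP} and Chan--Lai--Lee \cite{CLL}. These families depend on finitely many parameters. Apart from the explicit solutions in \cite{AC}, they are obtained as limits of expanding solitons with prescribed Ricci tensor at one point. They do not tell us which geometries can appear at infinity. In this paper we answer that question for collapse along a torus of any rank.

Let $1\le m\le k$ and $n=k+m$. The torus $T=\R^m/2\pi\mathbb Z^m$ acts on $\R^n=\C^m\times\R^{k-m}$ by rotating the coordinates $z_1,\dots,z_m$. Let $\gamma_a$ be the rotation field of $z_a$, and let $\Gamma_a=\{z_a=0\}$. A metric is called {\it invariant} if it is preserved by $T$ and by $z\mapsto\bar z$. For such a metric we put
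$$\cG_{ab}=\langle\gamma_a,\gamma_b\rangle,\qquad \rho=\min_a\dist(\cdot,\Gamma_a).$$
An invariant gradient steady soliton is called {\it toral of rank $m$} if $Rm\ge0$, $Rc>0$, $f$ has a critical point, the fields $\gamma_a$ are bounded, and balls of large radius $s$ about a fixed point have volume at least $cs^k$. The last two conditions say that the soliton collapses along the orbits and in no other direction.

By {\it data} we mean a flat metric on $T$, given by a positive definite matrix $Q=(Q_{ab})$, a vector $\xi\in\R^k$, and nonempty compact sets $A_1,\dots,A_m\subset\R^k$. We write $r_a=\sqrt{Q_{aa}}$ and
$$\cC=\{y\in\R^k:\ \nu\cdot y\ge0\ \text{ for all }\nu\in A_1\cup\dots\cup A_m\}.$$
The data are {\it admissible} if
\begin{itemize}
\item[(A1)] $|\nu|=r_a$ and $\xi\cdot\nu=2$ for all $\nu\in A_a$;
\item[(A2)] $\nu\cdot\nu'\le-|Q_{ab}|$ for all $\nu\in A_a$, $\nu'\in A_b$ with $a\ne b$;
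\item[(A3)] $\xi\cdot y>0$ on $\cC\setminus\{0\}$.
\end{itemize}
A toral soliton {\it has these data at infinity} if $\cG\to Q$ as $\rho\to\infty$, and its asymptotic cone is isometric to $\cC$ in such a way that $-f$ and $r_a\dist(\cdot,\Gamma_a)$ blow down to $\xi\cdot y$ and $\min_{\nu\in A_a}\nu\cdot y$. Thus $A_a$ is the set of normals of the part of $\partial\cC$ along which the $a$-th circle closes up.

\begin{teo}\label{teo1}
Any admissible data are the data at infinity of a toral soliton. This soliton lies at finite Gromov--Hausdorff distance from a convex subset of $\R^k$, and $|Rm|+|\cG-Q|\le Ce^{-c\rho}$.
\end{teo}

The conditions are also necessary.

\begin{teo}\label{teo2}
Every toral soliton has admissible data at infinity.
\end{teo}

The curvature operator is strictly positive unless the data are of product or K\"ahler type (Proposition \ref{positive}). For $k=2$ and $m=1$, Theorem \ref{teo1} recovers the existence of Lai's wings. The first case of higher rank is the following.

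\begin{cor}\label{cor4}
Consider a planar sector of angle $\alpha>0$ and a flat two-torus whose generating circles have arbitrary lengths and meet at an angle $\beta$. There is a four-dimensional toral soliton of rank two with this asymptotic cone and this limiting torus if and only if
$$\alpha\le\min\{\beta,\pi-\beta\}.$$
If the inequality is strict, then $Rm>0$.
\end{cor}

\begin{cor}\label{corinf}
For every $k\ge3$ and $1\le m\le k$, the toral solitons of dimension $k+m$ and rank $m$ with $Rm>0$ depend on infinitely many parameters.
\end{cor}

\begin{rem}
When $m=1$, condition (A1) says that $\cC$ circumscribes a circular cone. The same condition appears in the work of Bourni, Langford and Tinaglia \cite{BLT} on mean curvature flow in slabs, where solutions are built from regular polytopes and from simplices. Condition (A2) is a feature of higher rank. We assume the symmetry in Theorem \ref{teo2}, and we prove no uniqueness statement. In fact the data need not determine the soliton (Remark \ref{nonunique}).
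\end{rem}

Both theorems rest on the inequalities of Section 3. In Section 4 we write down a metric with $Rm\ge0$ and with the desired shape. In Section 5 we show that its Ricci flow keeps this shape up to a bounded error and subconverges to a soliton. Theorem \ref{teo2} is proved in Section 6, and the corollaries in Section 7.

\section{Background material}

We write $\Box=\partial_t-\Delta$. A complete metric with bounded curvature and $Rm\ge0$ generates a unique Ricci flow with bounded curvature. The flow preserves $Rm\ge0$ and all isometries, and continues while $R$ stays bounded \cite{Shi,CZ}. If $\Box w=0$, then
\begin{equation}\label{evol}
\Box|\nabla w|^2=-2|\nabla^2w|^2,\qquad \Box\Delta w=2\langle Rc,\nabla^2w\rangle,\qquad \Box R=2|Rc|^2 .
\end{equation}
Both $Rc$ and $\nabla^2w$ solve the Lichnerowicz heat equation. When $Rm\ge0$, that equation preserves the nonnegativity and the positivity of bounded solutions. For these facts, and for the maximum principles on noncompact manifolds, see \cite{Chow}. We shall also use the following.

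\begin{lemma}\label{harnack} {\bf (Hamilton \cite{H93})}
On a complete Ricci flow with bounded $Rm\ge0$, defined for $t>0$, every vector $U$ satisfies $\partial_tR+2\langle\nabla R,U\rangle+2Rc(U,U)\ge-R/t$.
\end{lemma}

Let $g$ be a complete invariant metric on $M=\R^n$. The fixed set $\hat N$ of $z\mapsto\bar z$ is a totally geodesic $k$-manifold orthogonal to the orbits. The chamber $N=\{z_a\ge0\text{ for all }a\}\subset\hat N$ is convex and isometric to $M/T$. On $\{\rho>0\}=N^\circ\times T$ we have $g=h+\cG_{ab}\,d\theta_ad\theta_b$, where $h$ is the metric of $N$.

\begin{lemma}\label{basic}
Suppose that $Rm\ge0$ and that $R$ and all $|\gamma_a|$ are at most $C_0$. Then, with constants depending only on $n$ and $C_0$:

(a) the injectivity radius is at least $c$;

(b) the functions $\dist(\cdot,\Gamma_a)$ and $\rho$ are concave on $N$;

(c) $|\gamma_a|\ge c\min\{1,\dist(\cdot,\Gamma_a)\}$, and $c\le\cG\le C$ where $\rho\ge1$;

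(d) $\nabla^2|\gamma|^2\ge-CR|\gamma|^2g$ for every Killing field $\gamma$.
\end{lemma}

\begin{proof}
Part (a) is Sharafutdinov's estimate for manifolds whose soul is a point \cite{Sh}. Part (b) is \cite[Theorem 1.10]{CG}, applied to one side of $\Gamma_a\cap\hat N$. If a circle subgroup of $T$ has a very short orbit, the center of mass of that orbit is a nearby fixed point. This gives the first assertion of (c). It also bounds from below the systole of the orbits in $\{\rho\ge1\}$, and the second assertion follows. Finally, $\frac12\nabla^2|\gamma|^2(U,U)=|\nabla_U\gamma|^2-Rm(U,\gamma,U,\gamma)$.
\end{proof}

Perelman \cite[Corollary 11.6]{P} proved the following. Given $w>0$, there are $C$ and $\tau$ such that, if a possibly incomplete Ricci flow with $Rm\ge0$ is defined on $[t-\tau s^2,t]$, and at time $t$ the ball $B(x,s)$ is relatively compact and has volume at least $ws^n$, then $R(x,t)\le Cs^{-2}$. We apply this on a covering, as Lai does in dimension three \cite{L2}.

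\begin{lemma}\label{quadratic}
Let $g(t)$, $t>t_0$, be a Ricci flow of metrics as in Lemma \ref{basic}. Suppose that every ball of radius $s$ in $\hat N$ has volume at least $c_0s^k$. Then $R\le C\big(\rho^{-2}+(t-t_0)^{-1}\big)$.
\end{lemma}

\begin{proof}
We may assume $\rho=\rho(x,t)\ge2$. Lift the flow to $N^\circ\times\R^m$. By Lemma \ref{basic}(c), the ball of radius $\rho/2$ about a lift of $x$ contains $B_N(x,\rho/4)\times\{|\theta|\le c\rho\}$ and has volume at least $c\rho^n$. Now use Bishop--Gromov and Perelman's estimate with $s=\min\{\rho/2,c\sqrt{t-t_0}\}$.
\end{proof}

\section{The area function}

Let $g$ be as in Lemma \ref{basic}. Define
$$\delta_a(x)=\inf\int|\gamma_a|\,ds ,$$
where the infimum is over curves from $\Gamma_a$ to $x$. Thus $2\pi\delta_a(x)$ is the least area of an invariant disc spanning the $\gamma_a$-orbit of $x$. By Lemma \ref{basic}(c),
\begin{equation}\label{deltadist}
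c\,(\dist(\cdot,\Gamma_a)-1)\le\delta_a\le \sup|\gamma_a|\cdot\dist(\cdot,\Gamma_a).
\end{equation}
We drop the index from $\delta$ and $\gamma$ when only one circle is involved.

The function $\delta$ is the Agmon distance for the potential $|\gamma|^2$, which vanishes nondegenerately on $\Gamma_a$. It is smooth near $\Gamma_a$, because there the graph of $d\delta$ is the union of the strong unstable manifolds of the equilibria of the Hamiltonian $\frac12(|p|^2-|\gamma|^2)$; see \cite{HS}. Along $\Gamma_a$, $\nabla^2\delta$ is the projection onto the normal plane.

Elsewhere $\delta$ is locally a distance function for the metric $|\gamma|^2g$, and it has the usual properties of one. It is locally semiconcave. It is smooth, with $|\nabla\delta|=|\gamma|$, off a closed null set, the cut locus. Every point is the endpoint of a minimizer $x(\tau)$, $\tau\in(-\infty,0]$, with $\dot x=\nabla\delta$, which converges exponentially to $\Gamma_a$ as $\tau\to-\infty$. The minimizer avoids the cut locus for $\tau<0$, and also at $\tau=0$ if $\delta$ has a $C^2$ lower support function there. Put
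$$I=\int_{-\infty}^0\big(Rc(\dot x,\dot x)+Rc(\gamma,\gamma)\big)\,d\tau .$$

\begin{prop}\label{area}
(a) For every minimizer, $I\ge2-2\big|\nabla|\gamma|\big|$ at the endpoint.

(b) Off the cut locus, $I\le2-\Delta\delta$ and $\nabla^2\delta\le C|\nabla\gamma|\,g$.

(c) If $a\ne b$, then $\langle\nabla\delta_a,\nabla\delta_b\rangle\le-|\langle\gamma_a,\gamma_b\rangle|$ almost everywhere.
\end{prop}

Part (a) is Hamilton's computation for minimal discs \cite{H99}. Part (b) is an analogue for areas of Perelman's inequality for distances \cite[Lemma 8.3]{P}. Its proof uses holomorphic variations, in the spirit of Micallef and Moore \cite{MM}.

\begin{proof}
Extend the metric complex bilinearly. Set $\omega=\nabla\gamma$, $X=\nabla\delta+i\gamma$, and $\cA U=\nabla_UX$, so that $\cA=\nabla^2\delta+i\omega$ is Hermitian. Since $\delta$ is invariant and $|\nabla\delta|=|\gamma|$, we have
\begin{equation}\label{harmonic}
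\langle X,X\rangle=0,\qquad \cA\bar X=\nabla_{\bar X}X=0 .
\end{equation}
Hence the orbits through a minimizer form a minimal surface with metric $|\gamma|^2(d\tau^2+d\theta^2)$. By the Gauss equation, the integrand of $I$ is at least $-2(\log|\gamma|)''$. Since $(\log|\gamma|)'\to1$ as $\tau\to-\infty$, we obtain (a).

We next show that
\begin{equation}\label{negative}
\langle\cA U,\bar U\rangle\le0\qquad\text{whenever}\quad\langle U,\bar X\rangle=0 .
\end{equation}
Extend $U$ to an invariant field along the minimal surface with $\nabla_XU=0$, that is, $U'=-i\omega U$. The field $\bar X$ solves the same equation, and $\langle U,\bar X\rangle$ stays zero. Differentiating \eqref{harmonic} gives $(\nabla_{\bar X}\cA)U=-R(U,\bar X)X-\cA\bar\cA U$. Also $\nabla_{\bar X}\bar U=0$ and $\nabla_{\bar X}U=-2i\omega U$. On invariant functions $d/d\tau$ agrees with $\nabla_{\bar X}$, so
$$\frac d{d\tau}\langle\cA U,\bar U\rangle=-\langle R(U,\bar X)X,\bar U\rangle-|\cA U|^2\le0 .$$
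As $\tau\to-\infty$, the matrix $-i\omega$ converges exponentially to a diagonalizable limit with eigenvalues $1,0,\dots,0,-1$. The solution that grows like $e^{-\tau}$ has nonzero product with $\bar X$, and the bounded solutions have zero product. So $U$ is bounded, and it converges to a vector tangent to $\Gamma_a$, on which $\cA$ vanishes. This proves \eqref{negative}.

By \eqref{harmonic}, $\cA X=2i\omega X$. Splitting off from an arbitrary $U$ its component along $X$, we get
\begin{equation}\label{upperA}
\langle\cA U,\bar U\rangle\le C|\omega|\,|U|\,|\langle U,\bar X\rangle|/|X| .
\end{equation}
For real $U$ this is the second inequality of (b).

Let $\cA^\perp$ be the compression of $\cA$ to the complexified orthogonal complement of $\nabla\delta$ and $\gamma$. Since $\cA$ annihilates $\bar X$ and $\bar\cA$ annihilates $X$,
$$|\nabla^2\delta|^2-|\omega|^2=\tr(\cA\bar\cA)=\tr(\cA^\perp\bar\cA^\perp)\ge0 ,$$
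because both factors are negative semidefinite by \eqref{negative}. The Bochner formulas for $|\nabla\delta|^2=|\gamma|^2$ now give
$$\frac d{d\tau}\Delta\delta=|\omega|^2-|\nabla^2\delta|^2-Rc(\dot x,\dot x)-Rc(\gamma,\gamma)\le-Rc(\dot x,\dot x)-Rc(\gamma,\gamma).$$
As $\Delta\delta=2$ on $\Gamma_a$, this completes (b).

For (c), consider
$$\sigma=\langle X_a,\bar X_b\rangle=\langle\nabla\delta_a,\nabla\delta_b\rangle+\langle\gamma_a,\gamma_b\rangle$$
along a minimizer for $\delta_a$. The flow of $\nabla\delta_a$ preserves $\Gamma_b$. So almost every minimizer keeps a positive distance from $\Gamma_b$, and meets the cut locus of $\delta_b$ in a null set of times. At the remaining times, \eqref{harmonic} and \eqref{upperA} give
$$\sigma'=\langle\cA_bX_a,\bar X_a\rangle\le C|\gamma_a|\,|\sigma|,$$
with $C$ depending on the minimizer. The singular part of $\sigma'$ is nonpositive by semiconcavity. Since $\int|\gamma_a|\,d\tau<\infty$ and $\sigma\to0$ as $\tau\to-\infty$, Gronwall's lemma gives $\sigma\le0$. The same holds with $-\gamma_b$ in place of $\gamma_b$.
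\end{proof}

Along a Ricci flow, the time derivative of $\int|\gamma|\,ds$ over a fixed minimizer is $-I$. Therefore we have:

\begin{cor}\label{heat}
Along a Ricci flow of metrics as in Lemma \ref{basic}:

(a) $\partial_t\delta\le-2+2\big|\nabla|\gamma|\big|$ in the sense of upper forward difference quotients;

(b) if a smooth function $\phi$ satisfies $\phi\le\delta$ for $t\le t_1$, with equality at $(x,t_1)$, then $|\nabla\phi|=|\gamma|$ and $\Box\phi\ge-2$ at $(x,t_1)$.
\end{cor}

\section{The initial metric}

Fix admissible data and put $\lambda=|\xi|$. For each $a$, choose finitely or countably many distinct vectors $\nu_j$, $j\in J_a$, which are dense in $A_a$, and real numbers $c_j$. Set
$$\ell_j(y)=\nu_j\cdot y-c_j,\qquad d_a=\inf_{j\in J_a}\ell_j,\qquad d=\min_ad_a,\qquad K=\{d\ge0\}.$$
We require that $d_a$ be finite and that, for some $N_0$ and all $y$ and $L\ge0$,
\begin{equation}\label{tame}
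\#\{j\in J_a:\ \ell_j(y)\le d_a(y)+L\}\le N_0(1+L).
\end{equation}

If $A_a$ is finite, any $c_j$ will do. Otherwise take $J_a=\{1,2,\dots\}$ and choose $c_j\le0$ inductively. There are finitely many ways to write $\nu_j=\sum\alpha_i\nu_i$ with linearly independent earlier vectors. In each of them $\sum\alpha_i=1$ by (A1), and $\ell_j-\sum\alpha_i\ell_i$ is a constant. Take $-c_j$ so large that all these constants exceed $j(1+\sum|\alpha_i|)$. Then an index $j\ge L$ in the set \eqref{tame} has $\nu_j$ outside the span of the vectors belonging to earlier indices of that set. So the set has at most $L+k$ elements.

The asymptotic cone of $K$ is $\cC$, the function $d_a$ blows down to $\min_{A_a}\nu\cdot y$, and $\ell_j(y+s\xi)=\ell_j(y)+2s$. In this section and the next, constants depend only on the data and on $N_0$, unless stated otherwise.

For $0<\eps\le1$ let
$$Z_a=\sum_{j\in J_a}e^{-\eps\ell_j},\qquad G^\eps_a=-\eps^{-1}\log Z_a .$$
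By \eqref{tame}, $d_a-C(\eps)\le G_a^\eps\le G_a^1\le d_a$. The Euclidean gradient $DG_a^\eps$ is a weighted average of the $\nu_j$. The matrix $-D^2G_a^\eps$ is $\eps$ times their covariance, so it is nonnegative with trace $\eps V_a$, where
\begin{equation}\label{var}
V_a=r_a^2-|DG_a^\eps|^2=\tfrac12Z_a^{-2}\sum_{i,j\in J_a}|\nu_i-\nu_j|^2e^{-\eps(\ell_i+\ell_j)} .
\end{equation}

Put $u_a=G_a^1$ and $\bar\nu_a=Du_a$. The vectors $\bar\nu_a$ satisfy (A2) and $\xi\cdot\bar\nu_a=2$, so they are linearly independent. Indeed, a linear relation equates two nonnegative combinations of disjoint subsets of them. By (A2) both combinations vanish, and pairing with $\xi$ shows that the relation is trivial. By compactness, $P=(\bar\nu_a\cdot\bar\nu_b)$ is uniformly positive definite. Hence
$$M=\{(y,z)\in\R^k\times\C^m:\ |z_a|^2=2u_a(y),\ a=1,\dots,m\}$$
is a smooth manifold on which $T$ and $z\mapsto\bar z$ act. Following the pattern of Guillemin's toric K\"ahler metrics \cite{Gu}, but treating the base and the torus independently, we define
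\begin{equation}\label{model}
g_0=dy^2+\sum_aq_a\,du_a^2+\cG_{ab}\,d\theta_ad\theta_b,\qquad \cG=(Q^{-1}+q)^{-1},\qquad q_a=\frac{r_a^{-2}}{e^{2u_a/r_a^2}-1},
\end{equation}
where $q=\diag(q_a)$. For $k=m=1$ this is the cigar.

\begin{prop}\label{initial}
The metric $g_0$ is smooth and complete, $Rm\ge0$, and $M$ is equivariantly diffeomorphic to $\C^m\times\R^{k-m}$. Let $v=\xi\cdot y$. There are constants $\Lambda,C,c_0>0$ such that:

(a) $\nabla^2v>0$, $Rc\le\Lambda\nabla^2v$, and $\pm\nabla^2(b\cdot y)\le\Lambda|b|\nabla^2v$ for all $b\in\R^k$;

(b) $\Delta v+|\cG-Q|\le C\sum_ae^{-c_0u_a}$;

(c) $|\gamma_a|\le r_a$ and $u_a\le\delta_a\le d_a+C$;

(d) $|y(x)-y(x')|\le\dist(x,x')\le|y(x)-y(x')|+C$.
\end{prop}

\begin{proof}
Let $S=(P+q^{-1})^{-1}$ and $S'=(Q+q^{-1})^{-1}$. Then
\begin{equation}\label{wood}
\big(\langle du_a,du_b\rangle\big)=q^{-1}-q^{-1}Sq^{-1},\qquad \cG=q^{-1}-q^{-1}S'q^{-1}.
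\end{equation}
The functions $q_a-1/(2u_a)$ and $q_a^{-1}$ are smooth in $u_a$ up to $u_a=0$, and $q_a^{-1}=2u_a+O(u_a^2)$. So \eqref{wood} shows that $g_0$ extends smoothly across $z_a=0$. It is complete because $y$ is proper and $1$-Lipschitz.

Put $E_a=r_a^2+q_a^{-1}$ and $E=\diag(E_a)$. Write $S^{-1}=E-F$ and $S'^{-1}=E-F'$. By (A1) and (A2), $|F'_{ab}|\le F_{ab}$ for all $a,b$. Since $E-F$ is positive definite, the Perron--Frobenius theorem shows that $E^{-1}F$ has spectral radius less than one. Comparing Neumann series gives
\begin{equation}\label{neumann}
|S'_{ab}|\le S_{ab},\qquad S_{aa}\ge S'_{aa}\ge1/E_a .
\end{equation}
With $\kappa_a=q_a+r_a^{-2}$, it follows that
\begin{equation}\label{calib}
|du_a|^2\le|\gamma_a|^2\le1/\kappa_a\le r_a^2 .
\end{equation}

Let $\eta_a$ be the one-form dual to $\gamma_a$. Since $dq_a=-2q_a\kappa_a\,du_a$, we have $d\cG=2\sum q_a\kappa_a\,du_a\otimes\eta_a^2$. Introduce the nonnegative tensors
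$$B_a=-D^2u_a+\kappa_a\,du_a^2,\qquad \hat B_a=B_a+\kappa_a\,\eta_a^2 ,$$
which are bounded by \eqref{calib}. The base metric $h$ is induced on the graph of the functions $\int\sqrt{q_a}\,du_a$ in $\R^{k+m}$. From this we find
\begin{equation}\label{hess}
\nabla^2(b\cdot y)=\sum_{a,e}S_{ae}\,(b\cdot\bar\nu_e)\,\hat B_a,\qquad
\nabla_h^2u_a=\kappa_a\,du_a^2-q_a^{-1}\sum_eS_{ae}B_e ,
\end{equation}
and, by the Gauss equation, $Rm_h=\sum S_{ab}B_a\wedge B_b$. Here $\wedge$ is the symmetric product for which $(B\wedge B)(U,U',U,U')=B(U,U)B(U',U')-B(U,U')^2$. The product of two nonnegative tensors is a nonnegative curvature operator.

Let $i,j$ denote base directions and $\alpha,\beta$ orbit directions. Up to symmetries, the other nonzero components of the curvature are given by
\begin{gather*}
Rm|_{\Lambda^2T}=-\tfrac14\sum_i\partial_i\cG\wedge\partial_i\cG,\qquad R_{ij\alpha\beta}=R_{i\alpha j\beta}-R_{i\beta j\alpha},\\
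R_{i\alpha j\beta}=-\tfrac12\nabla_i\nabla_j\cG_{\alpha\beta}+\tfrac14(\partial_j\cG\,\cG^{-1}\partial_i\cG)_{\alpha\beta}.
\end{gather*}
For a bivector $\zeta$, put $\zeta'_{ab}=(du_a\wedge du_b)(\zeta)$, $\zeta''_{ab}=(\eta_a\wedge\eta_b)(\zeta)$ and $\zeta_{ab}=(du_a\wedge\eta_b)(\zeta)$. We substitute \eqref{wood}, \eqref{hess} and
$$\partial_i\eta_a=2\sum_bq_b\kappa_b\,\cG_{ab}\,\partial_iu_b\,\eta_b,\qquad d(q_a\kappa_a)=-2q_a\kappa_a(q_a+\kappa_a)\,du_a .$$
The result is
\begin{align}\label{curv}
Rm(\zeta,\zeta)={}&\sum_{a,b}S_{ab}(\hat B_a\wedge\hat B_b)(\zeta,\zeta)-2\sum_a\kappa_a^2\zeta_{aa}^2/E_a\\
&+\sum_{a,b}\kappa_a\kappa_bS'_{ab}\big(\zeta'_{ab}\zeta''_{ab}+\zeta_{ab}\zeta_{ba}+2\zeta_{aa}\zeta_{bb}\big).\notag
\end{align}
The first sum is at least $\sum\kappa_a\kappa_bS_{ab}\big(\frac12\zeta_{ab}'^2+\frac12\zeta_{ab}''^2+\zeta_{ab}^2\big)$. By \eqref{neumann}, its terms with $a\ne b$ dominate the corresponding terms $\zeta'_{ab}\zeta''_{ab}+\zeta_{ab}\zeta_{ba}$. Also $S_{aa}+S'_{aa}\ge2/E_a$, and $\sum\kappa_a\kappa_bS'_{ab}\zeta_{aa}\zeta_{bb}\ge0$ because $S'>0$. Hence $Rm\ge0$.

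The same estimates give $Rm\le(2m+2)\sum S_{ab}\hat B_a\wedge\hat B_b$. Taking a trace, $Rc\le C\sum S_{ab}\hat B_a$. On the other hand, $\nabla^2v=2\sum S_{ab}\hat B_a$ by \eqref{hess}. A vector annihilated by all $\hat B_a$ has zero $z$-component, and its $y$-component is orthogonal to all $\nu_j$. By (A3) it is zero. This proves (a). So $v$ is a proper invariant function with positive Hessian, and the equivariant Morse lemma gives the diffeomorphism type. Part (b) follows from $S\le P^{-1}$ and $S\le q$.

The bounds $|\gamma_a|\le r_a$ and $u_a\le\delta_a$ follow from \eqref{calib}. Along a line segment in the convex set $\{u_a\ge0\text{ for all }a\}$, each $u_a$ is concave, and $\int_0^\infty\sqrt{q_a}\,du_a<\infty$. So the $g_0$-length of the segment exceeds its Euclidean length by at most $C$, which gives (d). Finally, move from $y$ in the direction $-\nu_j$, where $j\in J_a$. By (A2), $u_b$ does not decrease for $b\ne a$, and $u_a$ reaches zero within Euclidean distance $\ell_j(y)/r_a$. Thus $\delta_a\le\ell_j+C$.
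\end{proof}

\section{Proof of Theorem \ref{teo1}}

We prove the following more precise statement.

\begin{teo}\label{precise}
For $K$ as in Section 4, there are a toral soliton and an invariant $1$-Lipschitz map $Y$ from it to $\R^k$, with $f=-\xi\cdot Y$, such that the image of $Y$ is within Hausdorff distance $C$ of $K$ and
\begin{gather}\label{shape}
\dist(x,x')\le|Y(x)-Y(x')|+C,\qquad |r_a\dist(\cdot,\Gamma_a)-d_a(Y)|\le C,\\
|Rm|+|\cG-Q|\le Ce^{-c\rho}.\notag
\end{gather}
\end{teo}

Let $g(t)$ be the Ricci flow starting from $g_0$. Let $Y$ solve $\Box Y=0$ with initial value $y$, and put $v=\xi\cdot Y$ and $\tilde Y=Y-t\xi$. By \eqref{evol}, $Y$ remains $1$-Lipschitz. The inequalities of Proposition \ref{initial}(a) are preserved, since they compare solutions of the Lichnerowicz heat equation. By \eqref{evol} again, $R+\Lambda^2|\nabla v|^2$ and $\Delta v+\Lambda|\nabla v|^2$ are subsolutions of the heat equation. So the flow exists for all $t\ge0$, and
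$$R+\Delta v\le C,\qquad|\partial_tY|\le C\Delta v,\qquad g(t)\le g_0 .$$

In particular $|Y-y|\le Ct$. By a degree argument, $Y(N)$ contains every point lying at distance more than $Ct$ inside $y(N)$, and $y(N)$ contains a translate of $\cC$. As $Y$ is $1$-Lipschitz and $g(t)\le g_0$, the asymptotic volume ratio of $(\hat N,g(t))$ is at least $c$. Hence Lemma \ref{quadratic} applies. Using also $\Box R\le CR$ and Proposition \ref{initial}(b), we have
\begin{equation}\label{small}
R\le C(\rho^{-2}+t^{-1}),\qquad R\le Ce^{Ct}\sum_ae^{-c_0u_a(Y)} .
\end{equation}

We shall keep the sets $\Gamma_a$ in place with barriers whose ridges are rounded at a large scale $1/\eps$. This idea comes from the study of pyramidal fronts in reaction--diffusion equations \cite{Ta}. Let $\mu=\lambda\max r_a$, so that $\mu\ge2$ by (A1), and define on $\R^k$
$$\Phi_a=\sqrt{V_a}\,Z_a^2+\sum_{b\ne a}Z_b^\mu,\qquad \Theta_a=-\eps^{-1}\log(Z_a+\Phi_a),\qquad \vartheta_a=\frac{\Phi_a}{Z_a+\Phi_a}.$$
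We regard these as functions on $M\times[0,\infty)$ by evaluating them at $\tilde Y$, and we set $D_*=\min_a\Theta_a$. In Claims 1--3, $\eps$ is small and {\it the constants do not depend on $\eps$}.

\claim{1} {\it We have $|\nabla\Theta_a|\le r_a-V_a/(2r_a)+C\vartheta_a$ and $\Box\Theta_a\le-2-\vartheta_a+\eps V_a$.}

\medskip
By \eqref{var}, each summand of $\Phi_a$ is a product of powers of sums of exponentials with slopes $O(\eps)$. Hence $|D\Phi_a|\le C\eps\Phi_a$ and $|D^2\Phi_a|\le C\eps^2\Phi_a$. Also $\xi\cdot DZ_a=-2\eps Z_a$ and $\xi\cdot D\Phi_a\le-4\eps\Phi_a$. It follows that
$$D\Theta_a=DG_a^\eps+O(\vartheta_a),\qquad \xi\cdot D\Theta_a\ge2+2\vartheta_a,\qquad -D^2\Theta_a\le-D^2G_a^\eps+C\eps\vartheta_a .$$
Now $\Box\Theta_a=-\xi\cdot D\Theta_a-\tr(D^2\Theta_a\,dY\,dY^{t})$ and $0\le dY\,dY^t\le1$. The claim follows.

\claim{2} {\it Suppose that $\delta_a\ge\Theta_a-1$ on $[0,t_1]$ for all $a$. There are $c,C,L>0$, independent of $t_1$, such that wherever $D_*\ge L$ and $t\le t_1$,}
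\begin{equation}\label{decay}
R+\Delta v+|Y-y|+|\cG-Q|+\big|\nabla|\gamma_a|\big|\le Ce^{-cD_*},\qquad \partial_tD_*\le-1 .
\end{equation}

Let $W=\sum_ae^{-c\Theta_a}$. By Claim 1 we can fix $c\le c_0$ so that
\begin{equation}\label{W}
\Box W\ge cW .
\end{equation}
The hypothesis gives $\rho\ge(D_*-1)/\max r_a$, and we always have $u_a(Y)\ge D_*$. Use the first bound of \eqref{small} for large $t$ and the second for bounded $t$. We find $L$ such that $2R\le c$ where $D_*\ge L$. On that set $\Box(R+\Delta v)\le c(R+\Delta v)$, by \eqref{evol}. The inequality $R+\Delta v\le CW$ holds initially and where $D_*\le L$, so it holds everywhere by the maximum principle.

After increasing $L$, we have $\partial_t\Theta_a\le-2+C\Delta v\le-1$ where $D_*\ge L$. So if $D_*(x,t)\ge L$, then $D_*(x,t')\ge D_*(x,t)+t-t'$ for $t'\le t$, and
$$\int_0^t(R+\Delta v)(x,t')\,dt'\le Ce^{-cD_*(x,t)} .$$
With Proposition \ref{initial}(b), this bounds $|Y-y|$ and $|\cG-Q|$. Finally, $D_*$ is Lipschitz, so on a unit ball the oscillation of $|\gamma_a|^2$ and the negative part of its Hessian are $O(e^{-cD_*})$, by Lemma \ref{basic}(d). This bounds its gradient.

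\claim{3} {\it If $\eps$ is small enough, then $\delta_a\ge\Theta_a$ for all $a$ and all $t\ge0$.}

\medskip
We first show that, under the hypothesis of Claim 2,
\begin{equation}\label{sub}
\Box\Theta_a\le-2+C\big(|\gamma_a|-|\nabla\Theta_a|\big)_+\qquad\text{on }[0,t_1].
\end{equation}
If $\vartheta_a\ge\eps V_a$, this follows from Claim 1. Suppose that $\vartheta_a<\eps V_a$. Then $\Phi_a\le2\eps V_aZ_a$. Hence $Z_a\le2\eps\sqrt{V_a}$, and $Z_b^\mu\le C\eps^2V_a$ for every $b$. It follows that $e^{-\mu\eps D_*}\le C\eps^2V_a$. For small $\eps$ this forces $D_*\ge L$ and $e^{-cD_*}\le C\eps^2V_a$. By Claims 1 and 2,
$$|\gamma_a|-|\nabla\Theta_a|\ge V_a/(2r_a)-C\eps V_a\ge V_a/(4r_a).$$
Since $\Box\Theta_a\le-2+\eps V_a$, we obtain \eqref{sub}.

Let $\chi=\sigma e^{C't}(1+v^2)$ with $\sigma>0$. For large $C'$ we have $\Box\chi>C|\nabla\chi|$. At $t=0$ we have $\delta_a\ge u_a\ge\Theta_a$. Also $\chi$ grows quadratically in $|Y|$, while $\Theta_a$ grows at most linearly. So if $\delta_a>\Theta_a-\chi$ fails on $[0,t_1]$, there is a first point of contact. At that point Corollary \ref{heat}(b) gives $|\gamma_a|-|\nabla\Theta_a|\le|\nabla\chi|$ and
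$$-2\le\Box(\Theta_a-\chi)\le-2+C|\nabla\chi|-\Box\chi<-2,$$
which is absurd. Letting $\sigma\to0$, we get $\delta_a\ge\Theta_a$ on $[0,t_1]$.

The bound $\Box\Theta_a\le-1$ holds without any hypothesis. By the same contact argument, $\delta_a\ge\Theta_a$ at time $t_1$ implies $\delta_a\ge\Theta_a-(t-t_1)$ afterwards. So the hypothesis of Claim 2 holds on $[0,t_1+1]$, and Claim 3 follows by induction, starting from $t_1=0$.

\medskip
We now fix $\eps$. Then \eqref{decay} holds for all times. On $K$ we have
\begin{equation}\label{thetad}
\min\{d_a,\mu d\}-C\le\Theta_a\le d_a,\qquad d-C\le D_*\le d .
\end{equation}

\claim{4} {\it For every $t\ge0$, the image of $\tilde Y(\cdot,t)$ is within Hausdorff distance $C$ of $K$, and $g(t)$ and $\tilde Y$ satisfy \eqref{shape}.}

\medskip
Let $U_t=\{D_*(\cdot,t)\ge L\}$, so that $\tilde Y(U_t)\subset K$. Given $y_0\in K$, take $x$ with $y(x)=y_0+(t+L_1)\xi$, where $L_1$ is a large constant. By \eqref{decay} and \eqref{thetad}, $x$ cannot leave the region $D_*\ge L$ up to time $t$. So $x\in U_t$ and $|\tilde Y(x,t)-y_0|\le C$.

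For $x,x'\in U_t$, we use $g(t)\le g_0$, Proposition \ref{initial}(d) and \eqref{decay} to get $\dist_t(x,x')\le|Y(x)-Y(x')|+C$. Integrating Corollary \ref{heat}(a) with the help of \eqref{decay} gives
\begin{equation}\label{upper}
\delta_a(x,t)\le\delta_a(x,0)-2t+C\le d_a(\tilde Y(x,t))+C\qquad\text{for }x\in U_t .
\end{equation}
In particular $\rho\le C$ on $\partial U_t$, and $\rho\le C(1+D_*)$ on $U_t$.

Now let $x\in N\setminus U_t$, and let $x_s\in N$ be the point with $y=s\xi$. For large $s$ we have $x_s\in U_t$, $\rho(x_s)\ge cs$ by Claim 3, and $\dist_t(x,x_s)\le2\lambda s$. By concavity, along a minimizing geodesic from $x$ to $x_s$ the function $\rho$ is at least $c$ times the arclength. This geodesic meets $\partial U_t$, so $\dist_t(x,U_t)\le C$. We have proved everything except the comparison of $\dist(\cdot,\Gamma_a)$ with $d_a$.

From a point $y_0\in K$, move in the direction $-\nu_j$, where $j\in J_a$ realizes $d_a(y_0)$. By (A2) we reach $K\cap\{d_a=0\}$ within distance $d_a(y_0)/r_a$. Then \eqref{upper} and \eqref{deltadist} give $r_a\dist(\cdot,\Gamma_a)\le d_a(\tilde Y)+C$.

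For the reverse inequality it suffices to show that $d_a(\tilde Y)\le C$ on $\Gamma_a$, because $d_a(\tilde Y)$ is $r_a$-Lipschitz. Let $x\in\Gamma_a$, and take $x'$ with $\tilde Y(x')=\tilde Y(x)+s\xi+O(1)$. Then $\delta_a(x')\le r_a\lambda s+C$, while $\mu d(\tilde Y(x'))\ge2r_a\lambda s-C$. If $s$ is a large constant, Claim 3 and \eqref{thetad} force $d_a(\tilde Y(x'))\le C$. Hence $d_a(\tilde Y(x))\le C$.

\medskip
It remains to extract a soliton; from here on, auxiliary constants may depend on $K$. Let $p_t$ be the unique minimum point of $v(\cdot,t)$. It is fixed by the symmetries. By Claim 4 and (A3), $\tilde Y(p_t,t)$ is bounded, so $v(p_t,t)=\lambda^2t+O(1)$. The derivative of $v(p_t,t)$ is $\Delta v(p_t,t)$. Therefore there are $t_i\to\infty$ with
\begin{equation}\label{speed}
\liminf_{i\to\infty}\Delta v(p_{t_i},t_i)\ge\lambda^2 .
\end{equation}

\claim{5} {\it We have $\limsup_{t\to\infty}R(p_t,t)\le\lambda^2$.}

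\medskip
For large $L'$, let $x(t)\in N$ be the point with $y=(t+L')\xi$. Along this path $R+|\dot x|^2\le\lambda^2+Ce^{-cL'}$, by \eqref{decay} and $g(t)\le g_0$. Also $\dist_t(p_t,x(t))\le C(L')$. So the least value of $\int_{t_0}^{t_0+s}(R+|\dot x|^2)\,dt$ over paths from $p_{t_0}$ to $x(t_0+s)$ is at most $C(L')+(\lambda^2+Ce^{-cL'})s$, for $s\ge1$.

A minimizing path satisfies $\nabla_{\dot x}\dot x=2Rc(\dot x)+\frac12\nabla R$. Along it,
$$\frac d{dt}(R+|\dot x|^2)=\partial_tR+2\langle\nabla R,\dot x\rangle+2Rc(\dot x,\dot x)\ge-\frac{R+|\dot x|^2}t$$
by Lemma \ref{harnack}. Thus the least value is at least $R(p_{t_0},t_0)\,t_0\log(1+s/t_0)$. Let $t_0\to\infty$, then $s\to\infty$, and then $L'\to\infty$. This proves the claim.

\medskip
Consider the steady version of Perelman's Harnack expression \cite{P},
$$\cP=2\Delta v+|\nabla v|^2-R-\lambda^2 .$$
By \eqref{evol} it satisfies
\begin{equation}\label{P}
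\Box\cP=-2|Rc-\nabla^2v|^2 .
\end{equation}
Initially $\cP\le2\Delta v\le CW$. By \eqref{W}, $e^{-ct}W$ is a supersolution, and $W$ is bounded by Claim 4. Hence $\cP\le Ce^{-ct}$.

By Lemma \ref{basic}(a) and Hamilton's compactness theorem, a subsequence of $(M,g(t_i+t),p_{t_i})$ converges smoothly to an eternal flow $(M_\infty,g_\infty(t),p)$. The symmetries and the maps $Y(\cdot,t_i+t)-t_i\xi$ converge as well. We keep the names $Y$ and $v=\xi\cdot Y$ for the limits. In the limit $\cP\le0$, while $\cP(p,0)\ge0$ by \eqref{speed} and Claim 5. The strong maximum principle and \eqref{P} give $Rc=\nabla^2v$ at $t=0$. So $g_\infty(0)$ solves \eqref{steady} with $f=-v$, and it inherits the estimates of Claim 4.

The function $v$ is convex, proper and bounded below on $M_\infty$. A regular sublevel set is diffeomorphic to one in $M$, so $M_\infty$ is contractible. If $Rc$ had a null vector, Hamilton's strong maximum principle \cite{H86} would split off a line. The function $v$ would be affine on this line, which is impossible. Hence $Rc>0$, and $M_\infty$ is equivariantly diffeomorphic to $T_pM_\infty=\C^m\times\R^{k-m}$. The volume bound follows from \eqref{shape} and Lemma \ref{basic}(a). This proves Theorem \ref{precise}, and with it Theorem \ref{teo1}. \qed

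\section{Proof of Theorem \ref{teo2}}

Let $(M,g,f)$ be toral and let $v=-f$. Since $Rc>0$, the function $v$ is invariant and grows linearly. The quantity $R+|\nabla v|^2$ is constant, so the curvature is bounded. Let $g(t)$ be the Ricci flow obtained by pulling back $g$ along the flow of $-\nabla v$.

The orbits are bounded, so the volume hypothesis gives $\hat N$ Euclidean volume growth. Lemma \ref{quadratic} and Lemma \ref{basic}(d) then yield, for $\rho\ge1$,
$$R\le C\rho^{-2},\qquad \big|\nabla|\gamma_a|\big|\le C\rho^{-1}.$$
The faces of $N$ are totally geodesic. By the Heintze--Karcher and Bishop inequalities, the set $\{\rho\le L\}$ meets a ball of radius $s\ge L$ in $N$ in volume at most $CLs^{k-1}$. So the blow-down $\bar\rho$ of $\rho$ is positive on a dense subset of the asymptotic cone.

\claim{1} {\it The asymptotic cone is a convex cone $\cC\subset\R^k$ whose interior is $\{\bar\rho>0\}$. The function $v$ blows down to $\xi\cdot y$ for some $\xi$. There is $Q$ such that $|\cG-Q|\le C\rho^{-1}$ and $|\nabla\gamma_a|\le C\rho^{-3/2}$ for large $\rho$.}

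\medskip
By Corollary \ref{heat}(a), $\partial_t\delta_a\le-1$ where $\rho$ is large. By \eqref{deltadist}, if $\rho(x,t)$ exceeds a suitable constant $L$, then $\rho(x,t')\ge c(\rho(x,t)+t-t')$ for $t'\le t$. Hence
$$\int_{-\infty}^tR(x,t')\,dt'\le C/\rho(x,t).$$
Let $M'$ be the set of points where $\rho>L$ at some time. By Shi's estimates, on $M'$ the metrics $g(t)$ increase smoothly, as $t\to-\infty$, to a flat metric $g_{-\infty}$. It is complete, because $\rho(x,t)\to\infty$. Its base is connected and has Euclidean volume growth, so the base is $\R^k$. The squared lengths of the Killing fields of $T$ are bounded and convex, hence constant. Thus $g_{-\infty}=dy^2+Q_{ab}\,d\theta_ad\theta_b$. We have $g\le g_{-\infty}$ on $M'$, and
$$g\ge(1-C/\rho)\,g_{-\infty}\qquad\text{where }\rho>L .$$

The flow of $\nabla v$ preserves $g_{-\infty}$, and $\nabla v$ is bounded. So $\nabla v$ is a constant vector $\xi$ in the coordinates $y$, and $dv=\xi\cdot dy+O(1/\rho)$. The superlevel sets of $\rho$ in $N$ are convex. Hence on $\{\rho\ge L'\}$ the distance of $N$ agrees with $|y-y'|$ up to a factor $1+O(1/L')$. It follows that $y$ blows down to an isometry of the asymptotic cone onto a cone $\cC\subset\R^k$. This cone is convex, being a geodesic space. The set $\{\bar\rho>0\}$ is open in $\R^k$, and $\bar\rho$ is concave, so this set is the interior of $\cC$.

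Finally, apply Lemma \ref{basic}(d) on balls of radius $\sqrt\rho$ to get $|\nabla\cG|\le C\rho^{-3/2}$. This bounds $\nabla\gamma_a$, and the claim is proved. Since $v$ grows linearly, (A3) holds on $\cC$.

\medskip
By Proposition \ref{area}(c), $\delta_b$ does not decrease when we follow a minimizer for $\delta_a$ back towards $\Gamma_a$. So if $\rho$ is large at the endpoint, then $|\gamma_a|$ is close to $r_a$ along the minimizer outside a fixed neighborhood of $\Gamma_a$. Therefore $\delta_a$ and $r_a\dist(\cdot,\Gamma_a)$ have the same blow-down $\bar\delta_a$. It is concave and homogeneous by Lemma \ref{basic}(b). Let $A_a$ be the closure of the set of its gradients. Then
$$\bar\delta_a(y)=\min_{\nu\in A_a}\nu\cdot y\qquad\text{on }\cC .$$
The functions $\bar\delta_a$ are positive in the interior of $\cC$, and at each boundary point one of them vanishes. So $\cC$ is the cone determined by the sets $A_a$.

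\claim{2} {\it Conditions {\rm (A1)} and {\rm (A2)} hold.}

\medskip
By Proposition \ref{area}(b) and Claim 1, $\nabla^2\delta_a\le C\rho^{-3/2}g$. Hence, under blow-down, $\nabla\delta_a$ converges to $D\bar\delta_a$ locally in $L^1$ in the interior of $\cC$. This gives $|\nu|=r_a$ on $A_a$. The Hessian bound and the Lipschitz bound also show that the average of $|\Delta\delta_a|$ off the cut locus, over a ball of radius $s$ on which $\rho\ge s$, is $O(1/s)$.

Along a minimizer, the soliton equation gives
$$\frac d{d\tau}\langle\nabla v,\dot x\rangle=Rc(\dot x,\dot x)+Rc(\gamma_a,\gamma_a).$$
So $\langle\nabla v,\nabla\delta_a\rangle=I$, and by Proposition \ref{area},
$$2-C/\rho\le\langle\nabla v,\nabla\delta_a\rangle\le2-\Delta\delta_a .$$
In the limit $\xi\cdot D\bar\delta_a=2$ almost everywhere. This proves (A1).

Proposition \ref{area}(c) gives $D\bar\delta_a\cdot D\bar\delta_b\le-|Q_{ab}|$ almost everywhere. Let $\nu\in A_a$ and $y=s\xi-\nu$, which is an interior point of $\cC$ for large $s$. By (A1), $\nu$ is the only element of $A_a$ realizing $\bar\delta_a(y)$. The elements of $A_b$ realizing $\bar\delta_b(y)$ are those which maximize $\nu\cdot\nu'$. Approaching $y$ through points where the inequality holds, we conclude that $\max_{\nu'\in A_b}\nu\cdot\nu'\le-|Q_{ab}|$. This is (A2), and Theorem \ref{teo2} is proved. \qed

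\section{Further remarks}

Call admissible data {\it decomposable} if the sets $A_1,\dots,A_m$ can be divided into two nonempty, mutually orthogonal groups. Call them {\it of K\"ahler type} if each $A_a$ is a single vector and equality always holds in (A2).

For $\nu\in A_a$, conditions (A1) and (A2) show that, at the point $\frac12r_a^2\xi-\nu$, the constraint $\nu\cdot y\ge0$ is an equality and all the other constraints are strict. So every $\nu\in A_a$ is the unique normal at some point of $\partial\cC$, near which $\partial\cC=\{\bar\delta_a=0\}$.

\begin{prop}\label{positive}
If the data of a toral soliton are neither decomposable nor of K\"ahler type, then its curvature operator is positive.
\end{prop}

\begin{proof}
Suppose that $M=M_1\times M_2$. There is no flat factor, since $Rc>0$. Each $\gamma_a$ acts on exactly one factor, because $\Gamma_a$ has codimension two. If no $\gamma_a$ acted on one of the factors, $R$ would not tend to zero as $\rho\to\infty$. So both factors occur, and each $\dist(\cdot,\Gamma_a)$ depends only on one of them. The data are then decomposable. Hence $M$ is irreducible.

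As $M$ is not Einstein, Berger's classification shows that its holonomy is $SO(n)$ or $U(n/2)$. In the first case $Rm>0$, since the image of $Rm$ is the holonomy algebra by Hamilton's strong maximum principle \cite{H86}.

In the second case each $\gamma_a$ has an invariant moment map vanishing on $\Gamma_a$. Its Hessian has norm $|\nabla\gamma_a|\le C\rho^{-3/2}$. So it blows down to a linear function $p_a\cdot y$ which vanishes on $\{\bar\delta_a=0\}$, and $p_a\cdot p_b=Q_{ab}$. By the observation above, every $\nu\in A_a$ equals $\pm p_a$. By (A1) the sign is determined, and the data are of K\"ahler type.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor4}]
A sector has two normals, so $A_1=\{\nu_1\}$ and $A_2=\{\nu_2\}$. Then $\nu_1\cdot\nu_2=-r_1r_2\cos\alpha$ and $Q_{12}=r_1r_2\cos\beta$, and (A2) reads $\cos\alpha\ge|\cos\beta|$. Condition (A1) determines $\xi$. When (A2) holds, $\xi$ is a combination of $\nu_1$ and $\nu_2$ with positive coefficients, which gives (A3). Now apply Theorems \ref{teo1} and \ref{teo2} and Proposition \ref{positive}.
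\end{proof}

\begin{proof}[Proof of Corollary \ref{corinf}]
Take a basis of unit vectors $\nu_1,\dots,\nu_k$ with negative mutual products. Let $A_a=\{\nu_a\}$ for $a<m$, and let $A_m=\{\nu_m,\dots,\nu_k\}$. Let $Q$ be the identity, and define $\xi$ by (A1). The inverse of the Gram matrix of the basis has positive entries, so (A3) holds. The inequalities (A2) are strict. We may therefore add to $A_m$ an arbitrary nonempty closed subset of a small neighborhood of $\nu_k$ in the $(k-2)$-sphere $\{|\nu|=1,\ \xi\cdot\nu=2\}$. The resulting data are admissible and satisfy the hypothesis of Proposition \ref{positive}. The asymptotic cone determines $A_1\cup\dots\cup A_m$ up to an orthogonal transformation.
\end{proof}

\begin{rem}\label{nonunique}
Suppose that the sets $A_a$ are finite and contain more than $k$ vectors in all. Then infinitely many nonisometric solitons have these data. To see this, choose the $c_j$ so that $K$ is a simple polyhedron. It has more than $k$ facets, hence at least two vertices, so it is not isometric to $\cC$.

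The Gromov--Hausdorff distance $d_{GH}(K,\cC)$ is finite, since $K$ lies between two translates of $\cC$. It is also positive. Otherwise there would be a sequence of almost isometries from $\cC$ to $K$. They would keep the vertex of $\cC$ in a bounded set, because $\cC$ contains no line, and so they would subconverge to an isometry.

The constant in Theorem \ref{precise} does not depend on the $c_j$. Hence the soliton $M_s$ built from $sK$ satisfies $d_{GH}(M_s,\cC)=s\,d_{GH}(K,\cC)+O(1)$, and this takes infinitely many values.
\end{rem}

\begin{thebibliography}{99}

\bibitem{AC} V. Apostolov and C. Cifarelli, \emph{Hamiltonian $2$-forms and new explicit Calabi--Yau metrics and gradient steady K\"ahler--Ricci solitons on $\C^n$}, arXiv:2305.15626.

\bibitem{BLT} T. Bourni, M. Langford and G. Tinaglia, \emph{Ancient mean curvature flows out of polytopes}, Geom. Topol. 26 (2022), 1849--1905.

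\bibitem{Br} S. Brendle, \emph{Rotational symmetry of self-similar solutions to the Ricci flow}, Invent. Math. 194 (2013), 731--764.

\bibitem{CCCMM} H.-D. Cao, G. Catino, Q. Chen, C. Mantegazza and L. Mazzieri, \emph{Bach-flat gradient steady Ricci solitons}, Calc. Var. Partial Differential Equations 49 (2014), 125--138.

\bibitem{CCL} P.-Y. Chan, R. J. Conlon and Y. Lai, \emph{A family of K\"ahler flying wing steady Ricci solitons}, arXiv:2403.04089.

\bibitem{CLL} P.-Y. Chan, Y. Lai and M.-C. Lee, \emph{Higher-dimensional flying wing steady Ricci solitons}, arXiv:2510.23005.

\bibitem{CG} J. Cheeger and D. Gromoll, \emph{On the structure of complete manifolds of nonnegative curvature}, Ann. of Math. 96 (1972), 413--443.

\bibitem{CZ} B.-L. Chen and X.-P. Zhu, \emph{Uniqueness of the Ricci flow on complete noncompact manifolds}, J. Differential Geom. 74 (2006), 119--154.

\bibitem{Chow} B. Chow et al., \emph{The Ricci flow: techniques and applications}, Parts I and II, Amer. Math. Soc., 2007 and 2008.

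\bibitem{De} Y. Deng, \emph{Classification of four-dimensional $\kappa$-noncollapsed steady gradient Ricci solitons with nonnegative sectional curvature}, arXiv:2611.39905.

\bibitem{Fa} H. Fang, \emph{Symmetry and uniqueness of four-dimensional steady Ricci solitons}, arXiv:2612.01639.

\bibitem{Gu} V. Guillemin, \emph{Kaehler structures on toric varieties}, J. Differential Geom. 40 (1994), 285--309.

\bibitem{H86} R. S. Hamilton, \emph{Four-manifolds with positive curvature operator}, J. Differential Geom. 24 (1986), 153--179.

\bibitem{H93} R. S. Hamilton, \emph{The Harnack estimate for the Ricci flow}, J. Differential Geom. 37 (1993), 225--243.

\bibitem{H99} R. S. Hamilton, \emph{Non-singular solutions of the Ricci flow on three-manifolds}, Comm. Anal. Geom. 7 (1999), 695--729.

\bibitem{HS} B. Helffer and J. Sj\"ostrand, \emph{Puits multiples en m\'ecanique semi-classique V: \'etude des minipuits}, in Current topics in partial differential equations, Kinokuniya, 1986, 133--186.

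\bibitem{L1} Y. Lai, \emph{A family of 3d steady gradient solitons that are flying wings}, arXiv:2010.07272.

\bibitem{L2} Y. Lai, \emph{3D flying wings for any asymptotic cones}, arXiv:2207.02714.

\bibitem{L3} Y. Lai, \emph{$O(2)$-symmetry of 3D steady gradient Ricci solitons}, arXiv:2205.01146.

\bibitem{LP} L. Lavoyer and L. T. Peachey, \emph{Steady gradient Ricci solitons with $O(p)\times O(q)$ symmetry}, arXiv:2509.25081.

\bibitem{MM} M. J. Micallef and J. D. Moore, \emph{Minimal two-spheres and the topology of manifolds with positive curvature on totally isotropic two-planes}, Ann. of Math. 127 (1988), 199--227.

\bibitem{P} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem{Sh} V. A. Sharafutdinov, \emph{The radius of injectivity of a complete open manifold of nonnegative curvature}, Dokl. Akad. Nauk SSSR 231 (1976), 46--48.

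\bibitem{Shi} W.-X. Shi, \emph{Deforming the metric on complete Riemannian manifolds}, J. Differential Geom. 30 (1989), 223--301.

\bibitem{Ta} M. Taniguchi, \emph{Traveling fronts of pyramidal shapes in the Allen--Cahn equations}, SIAM J. Math. Anal. 39 (2007), 319--344.

\end{thebibliography}

\end{document}
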